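# Local uniqueness for Gaussian level sets and applications

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the local uniqueness conjecture of Duminil-Copin, Rivera, Rodriguez and Vanneuville for smooth Gaussian fields in dimension $d\ge3$. At every supercritical level, an excursion set has a single large component in a cube, outside an event of exponentially small probability. We then apply this to random hypersurfaces. The zero set of a Kostlan polynomial of degree $n$ on $\mathbb S^d$ has one giant component, whose intermediate Betti numbers are at least $cn^{d/2}$, and all its other components have diameter $O(n^{-1/2}\log n)$. The same holds for heat-regularized random sums of eigenfunctions on any compact manifold.

**Contents.** 1. Introduction. 2. Probabilistic estimates. 3. Construction of a dense component. 4. Uniqueness at a fixed level. 5. Application to random hypersurfaces. Appendix A. Some topological lemmas.

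## 1. Introduction

We show in this article that when the level sets of a smooth random function percolate, they consist of one large piece and of very small ones. The setting is that of [DRRV]. Let $d\ge3$, let $W$ be white noise on $\mathbb R^d$, and let $f=q*W$. The function $q$ is radial, nonnegative, not identically zero and of class $C^{10}$, and for some $\varepsilon>0$ and $\beta>d$,
$$
\partial^\alpha q(x)=O(|x|^{-d/2-\varepsilon})\quad(|\alpha|\le10),\qquad
\partial^\alpha q(x)=O(|x|^{-\beta})\quad(|\alpha|\le1).
$$
The field $f$ is stationary, ergodic and almost surely $C^4$. The main example is the Bargmann–Fock field, whose covariance is $e^{-\|x-y\|_2^2/2}$. Let $\theta(\ell)$ be the probability that $0$ lies in an unbounded component of $\{f\ge\ell\}$, and let $\ell_c=\sup\{\ell:\theta(\ell)>0\}$.

Cubes are closed and parallel to the axes. Distances in $\mathbb R^d$ are measured in the sup norm. We say that a closed set $Z$ has **property $U(Q,r)$** in a cube $Q$ if one component of $Z\cap Q$, called the main one, meets every cube of side $r$ contained in $Q$, and all the other components have diameter less than $r$.

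**Theorem 1.** *Let $\ell<\ell_c$. There exist $C,c>0$ such that, for every cube $Q$ of side $R$ and every $1\le r\le R$,*
$$
\mathbb P\big(\{f\ge\ell\}\text{ does not have }U(Q,r)\big)\le CR^de^{-cr}.\tag{1.1}
$$
*If $|\ell|<\ell_c$, the same estimate holds for $\{f=\ell\}$.*

With $r$ proportional to $R$, this is the local uniqueness statement conjectured in [DRRV, §1.2]. It has the following consequence.

**Corollary 1.1.** *Let $\ell<\ell_c$. The probability that $\{f\ge\ell\}$ has a bounded component of diameter at least $r$ which meets $[-1,1]^d$ is at most $Ce^{-cr}$. If $|\ell|<\ell_c$, the same holds for $\{f=\ell\}$.*

*Proof.* Suppose that the diameter lies in $[j,j+1)$, with $j\ge2$. The component is contained in $Q=[-5j,5j]^d$ and misses the corner cubes of side $j$. Hence $U(Q,j)$ fails. We sum (1.1) over $j$. ∎

**Remark 1.2.** For $\ell<-\ell_c$ the complement of $\{f\ge\ell\}$ is subcritical, and bounded components can be controlled through their boundaries. The difficult range is $-\ell_c\le\ell<\ell_c$. It contains the nodal level for the Bargmann–Fock field, since then $\ell_c>0$ by [DRRV]. Estimates such as Corollary 1.1 appear as a hypothesis in the limit theorems of [Mc]; see also the range $\ell<-\ell_c$ in [CLSX].

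Local uniqueness is known for Bernoulli percolation [CCN, GM, Pi], for the discrete Gaussian free field [DGRS] and for the vacant set of random interlacements [GRS]. For smooth fields, the closest results are due to Severo. He proved that the unbounded component is unique [Se2], and he established the following estimate, which we shall use.

**Theorem** (Severo [Se1, Theorem 1.2], as recalled in [DRRV, §1.2]). *For $\ell<\ell_c$ there is $c>0$ such that, for $r$ large,*
$$
\mathbb P\big([-r,r]^d\text{ meets no unbounded component of }\{f\ge\ell\}\big)\le e^{-cr^{d-1}}.\tag{1.2}
$$

The obstacle to going further is that $f$ may be analytic. It cannot then be modified in one place without being modified everywhere.

Two standard facts used here also appear in the work of Burq and Lebeau [BL] on random functions. The law is invariant under the isometries of a Hilbert space, so one may choose the coordinates. Lipschitz functionals concentrate, with constants read off the reproducing kernel. Here we choose positive wave packets as coordinates, and we apply concentration to the distance from $f$ to a set of good configurations.

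Raising a few wave packets attaches a given component to the large one, but their tails may create other connections. The main new step is Lemma 4.2. It shows that if a configuration can be produced in this way at many places, then each of its antecedents offered many places to choose from. These two multiplicities cancel.

Section 2 contains the Gaussian estimates. In Section 3 we construct a dense component above the level $\ell$, and in Section 4 we prove Theorem 1. Section 5 treats random hypersurfaces of compact manifolds. Theorem 2 there establishes, for two ensembles, the picture of a percolating component proposed by Sarnak [Sa] after simulations of Barnett. Giant excursion sets on $\mathbb S^2$ were studied by Muirhead and Wigman [MW]. The lower bounds for Betti numbers of Gayet and Welschinger [GW] come from small components, whereas ours concern the giant one. Our method needs nonnegative wave packets, so it does not cover spherical harmonics of a single degree. Some elementary topology is collected in the appendix.

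## 2. Probabilistic estimates

The norm $\|g\|_{C^k(Q)}$ is the largest of the sup norms on $Q$ of the partial derivatives of order at most $k$. Gaussian concentration on each unit cube gives, for $Q$ of side $R\ge1$,
$$
\mathbb P(\|f\|_{C^2(Q)}>\Lambda)\le CR^de^{-c\Lambda^2}.\tag{2.1}
$$
We use without comment the following fact. If a closed connected set contains $y$ and leaves a cube around $y$, then it contains a continuum in that cube joining $y$ to the boundary.

### 2.1. Wave packets

**Lemma 2.1.** *There is a Schwartz function $\psi\ge0$, with $\psi_*:=\min_{[-1,1]^d}\psi>0$, such that $f$ can be realized as*
$$
f=f'+\sum_{z\in\mathbb Z^d}\xi_z\psi_z,\qquad \psi_z=\psi(\cdot-z).
$$
*Here the $\xi_z$ are independent standard Gaussians and $f'$ is an independent Gaussian field. Moreover $\sum_z\psi_z\equiv\int\psi$.*

*Proof.* Take $\psi=\varphi^2$, where $\hat\varphi\ge0$ is smooth, even, nonzero and supported near $0$. Since $\hat q$ is continuous and $\hat q(0)>0$, we can normalize so that $|\hat\psi|\le|\hat q|$. Poisson's formula gives $\sum\psi_z=\int\psi$ and $\sum\psi_z(x)\psi_z(y)=\psi*\psi(x-y)$. We take for $f'$ the stationary field with spectral density $\hat q^2-\hat\psi^2$. ∎

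We write $Y=(f,\nabla f,\xi)$ and regard $\xi_z$ as located at $z$. Any two coordinates of $Y$ located at $x$ and $y$ satisfy
$$
|\operatorname{Cov}|\le C_0(1+|x-y|)^{-\beta}.\tag{2.2}
$$

### 2.2. Stability

The next two lemmas are versions of arguments of Nazarov and Sodin [NS]. We say that $g$ is *$\tau$-stable* on $Q$ if, at every point of every face $F$ of $Q$,
$$
\max\big(|g-\ell|,\ |\partial_ig|\text{ for the directions }i\text{ tangent to }F\big)>\tau .
$$
The faces include $Q$ itself and its vertices.

**Lemma 2.2.** *Let $g_0,g_1\in C^2(Q)$. Suppose that $g_0$ is $\tau$-stable and that $t=\|g_1-g_0\|_{C^1(Q)}\le\tau/2$. Then a $C^1$ diffeomorphism of $Q$, which preserves the faces and moves points by at most $2t/\tau\le1$, maps $\{g_0\ge\ell\}$ onto $\{g_1\ge\ell\}$ and $\{g_0=\ell\}$ onto $\{g_1=\ell\}$. In particular, $U(Q,r)$ for either excursion set implies $U(Q,r+2)$ for the other.*

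*Proof.* Put $g_s=g_0+s(g_1-g_0)$. If $g_s(y)=\ell$, then $|\partial_ig_s(y)|>\tau/2$ for a direction $i$ tangent to the smallest face containing $y$. Near $(s,y)$, the field $V=-(g_1-g_0)(\partial_ig_s)^{-1}e_i$ is tangent to the faces, has size at most $2t/\tau$, and satisfies $\partial_sg_s+V\cdot\nabla g_s=0$. We patch these fields by a partition of unity, using $V=0$ away from $\{g_s=\ell\}$, and take the flow. ∎

**Lemma 2.3.** *Let $Q_1,\dots,Q_n$, $n\le3$, be cubes of side $\rho\ge1$ whose mutual distances exceed a suitable constant. Let $\tau\le1\le\Lambda$. The probability that, on each $Q_i$, the function $f$ has $C^2$ norm at most $\Lambda$ and is not $\tau$-stable is at most $(C\rho^d\Lambda^{d+1}\tau)^n$.*

*Proof.* Suppose that stability fails on a face of dimension $m$. Then $f-\ell$ and its $m$ tangential derivatives are at most $C\Lambda\tau$ in absolute value on a subset of that face of measure at least $c\tau^m$. The vector $(f(0),\nabla f(0))$ is nondegenerate. By (2.2), the values of $(f,\nabla f)$ at $n$ distant points have a uniformly bounded joint density. Markov's inequality on the product of the $n$ faces therefore gives a factor $C\rho^m(\Lambda\tau)^{m+1}\tau^{-m}$ for each face. ∎

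In particular, on a given cube, $f$ is almost surely $\tau$-stable for some $\tau>0$.

### 2.3. Concentration and bad cells

In this subsection $Y$ may be any centered continuous Gaussian field satisfying (2.2). The next inequality is a multiplicative form of the covariance bound of Muirhead [Mu].

**Proposition 2.4.** *Let $D_1,\dots,D_n$ be compact sets. Let $X_i\in[0,1]$ be a function of $Y|_{D_i}$ which is $\Lambda$-Lipschitz for the sup norm. Let $\kappa_{ij}$ bound the absolute covariances between $Y|_{D_i}$ and $Y|_{D_j}$. Then, for $\lambda>0$,*
$$
\mathbb E\,e^{-\lambda\sum X_i}\le\exp\Big(\frac{\lambda^2\Lambda^2}{2}\sum_{i\ne j}\kappa_{ij}\Big)\prod_i\mathbb E\,e^{-\lambda X_i}.
$$

*Proof.* By discretization and regularization, we may assume that $X_i$ is a smooth function of finitely many coordinates, with $\sum_x|\partial_xX_i|\le\Lambda$. Let $Y^0$ consist of independent copies of the blocks $Y|_{D_i}$. Put $Y^s=\sqrt s\,Y+\sqrt{1-s}\,Y^0$ and $\Psi=e^{-\lambda\sum X_i}$. Only the covariances between different blocks depend on $s$. Gaussian integration by parts gives
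$$
\frac d{ds}\mathbb E\Psi(Y^s)
=\frac{\lambda^2}2\sum_{i\ne j}\ \sum_{x\in D_i,\,y\in D_j}\operatorname{Cov}(Y_x,Y_y)\,\mathbb E\big[(\partial_xX_i\,\partial_yX_j\,\Psi)(Y^s)\big].
$$
This is at most $\frac12\lambda^2\Lambda^2\sum_{i\ne j}\kappa_{ij}\,\mathbb E\Psi(Y^s)$, and we integrate in $s$. ∎

Tile a cube of side $R$ by cubes of side $L\ge1$, called *cells*. Two cells are adjacent if they intersect. For each cell $a$, let $D_a$ be a compact set within distance $100L$ of $a$, and let $\mathcal A_a$ be a set of configurations on $D_a$. Given $t>0$, we call $a$ *good* if $\operatorname{dist}(Y|_{D_a},\mathcal A_a)<t$ in the sup norm, and *bad* otherwise.

**Proposition 2.5.** *There is $\eta=\eta(d,\beta,C_0)>0$ with the following property. Suppose that*
$$
\mathbb P(Y|_{D_a}\in\mathcal A_a)\ge1-\eta\ \text{ for all }a,\qquad L^{-\beta}\le\eta t^2 .
$$
*Then the probability that the union of the bad cells has a component of diameter at least $r$ is at most $R^de^{-r/L}$.*

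*Proof.* The function $X_a=(1-t^{-1}\operatorname{dist}(Y|_{D_a},\mathcal A_a))_+$ is $t^{-1}$-Lipschitz and vanishes when $a$ is bad. For $n$ cells at mutual distances at least $300L$, we have $\sum_{j\ne i}\kappa_{ij}\le CL^{-\beta}$, because $\beta>d$. Apply Proposition 2.4 with $\lambda=\log(1/\eta)$. For $\eta$ small, these cells are all bad with probability at most $(2\eta e^{C\lambda^2\eta})^n\le(3\eta)^n$.

A component of diameter at least $r$ contains a chain of $k=\lceil r/L\rceil$ distinct cells. There are at most $R^d3^{dk}$ such chains, and each contains at least $k/C_d$ cells at mutual distances at least $300L$. The result follows for $\eta$ small. ∎

A family of cells in a domain is *$r$-blocking* if its union meets every connected subset of the domain of diameter at least $r$. By Lemma A.1, outside the event of Proposition 2.5 and for $r\le R/2$, there is a connected $r$-blocking family of good cells.

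## 3. Construction of a dense component

### 3.1. One large cube

We adapt the merging argument of Benjamini and Tassion [BT], which was used for the free field in [DGRS].

**Proposition 3.1.** *Let $\ell_2<\ell_1<\ell_c$. Let $B\subset B'$ be concentric cubes of sides $3L$ and $7L$. With probability tending to $1$ as $L\to\infty$, one component of $\{f\ge\ell_2\}\cap B'$ fills a fraction at least $0.9\,\theta(\ell_1)$ of each of the $3^d$ cubes of side $L$ tiling $B$.*

*Proof.* **An auxiliary field.** Put
$$
\ell'=\tfrac12(\ell_1+\ell_2),\qquad \gamma=(\ell'-\ell_2)\Big/\!\int\psi,\qquad b=(\log L)^{1/8},\qquad A=C_1b,
$$
with $C_1$ such that $(A-b)\psi_*\ge b+|\ell'|$. Let $\Phi$ be the Gaussian distribution function. Let $\sigma_z$ be independent Bernoulli variables, independent of $Y$, with parameter
$$
p=1-\Phi(A-\gamma)/\Phi(A).
$$
For $L$ large, $p\ge e^{-A^2}$. Since $\Phi$ is log-concave, $\Phi(x-\gamma)\le(1-p)\Phi(x)$ for $x\le A$. Thus $\xi_z+\gamma$ stochastically dominates $\xi_z+\sigma_z(A-\xi_z)_+$. By Lemma 2.1, $f+\ell'-\ell_2$ stochastically dominates
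$$
g=f+\sum_z\sigma_z(A-\xi_z)_+\psi_z .
$$
The event in the statement is increasing, so it suffices to prove it for $\{g\ge\ell'\}$.

Let $\mathcal K$ be the set of components of $\{f\ge\ell'\}\cap B'$ that meet both $\partial B'$ and $\{f\ge\ell_1\}$. By the ergodic theorem, the unbounded components of $\{f\ge\ell_1\}$ together fill a fraction $\theta(\ell_1)+o(1)$ of each of the $3^d$ cubes. It is therefore enough to connect, in $\{g\ge\ell'\}\cap B'$, all the members of $\mathcal K$ that meet $B$.

**Typical configurations.** Divide $B'$ into tiles of side $m\sim C_2\sqrt{\log L}$, with $L/m$ an integer. Call a tile *tame* if $|f|$ and the $|\xi_z|$ are at most $b$ within distance $2$ of it. Put $k=\lceil\log^2L\rceil$. The following hold with probability tending to $1$.

- Every tile meets a member of $\mathcal K$. This follows from (1.2) for $C_2$ large, because $d-1\ge2$.
- $|\mathcal K|\le CL^{2d}$. Indeed $\|f\|_{C^1(B')}\le L$ by (2.1), so each member contains a cube of side $c/L$.
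- The components of the union of the tiles that are not tame have diameter less than $km$. This follows from (2.1) and Proposition 2.5 with $t=1$.

Fix such a realization of $Y$. In $B'\setminus B$, choose concentric cubical shells made of tiles, of thickness $3km$, separated by gaps of width $m$. There is room for $k$ consecutive groups of at least $\sqrt L$ shells each. Number the groups from the outside. Let $B_i$ be the cube enclosed by the $i$-th group, and put $B_0=B'$. By Lemma A.1, each shell contains a connected $km$-blocking family of tame tiles.

**Merging.** We reveal $\sigma$ group by group and merge members of $\mathcal K$ into classes. Let $n_i$ be the number of classes meeting $B_i$ after $i$ groups.

Suppose that, after $i$ groups, at least two classes meet $B_{i+1}$, and fix one of them. In each shell of group $i+1$, the blocking family meets this class and another one. Every tile meets some class. Hence there are two equal or adjacent tame tiles in the shell, one meeting the fixed class and one meeting a different class.

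Join these two classes by a path in the two tiles, covered by at most $Cm$ cubes $z+[-1,1]^d$. If $\sigma_z=1$ for all these $z$, then $g\ge\ell'$ on the path, and we merge the two classes. This has probability at least
$$
p^{Cm}\ge e^{-C(\log L)^{3/4}}\ge L^{-1/4},
$$
independently for the different shells. So, except with probability $CL^{2d}e^{-L^{1/4}}$, every class meeting $B_{i+1}$ is merged with another class meeting $B_i$. This gives $n_{i+1}\le\max(1,n_i/2)$. Since $2^k>|\mathcal K|$, we obtain $n_k\le1$ with probability tending to $1$. ∎

### 3.2. Renormalization

Tile a cube $Q$ of side $R\ge7L$ by cells of side $L$. For a cell $a$, let $a^*$ be the nearest cell, coordinate by coordinate, for which the concentric cube $B_a$ of side $7L$ lies in $Q$. Then $a\subset B_a$. If $a$ and $b$ are adjacent, then $a^*$ and $b^*$ are equal or adjacent.

**Proposition 3.2.** *Let $\ell<\ell_c$. There exist $\ell_*>\ell$ and $L_0$ such that the following holds for $L_0\le L\le D\le R/2$, outside an event of probability at most $R^de^{-D/L}$. There is a $D$-blocking family $\mathcal B$ of cells such that:*

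1. *there are nonempty continua $\mathcal C_a\subset B_a\cap\{f\ge\ell_*\}$, $a\in\mathcal B$, whose union is connected;*
2. *for $a\in\mathcal B$, the quantities $|f|$ and $|\xi_z|$ are at most $2\log L$ within distance $L$ of $B_a$.*

*Proof.* The function $\theta$ is monotone and positive on $(\ell,\ell_c)$. Near a point of continuity, choose $\ell<\ell_3<\ell_2<\ell_1<\ell_c$ with $\theta(\ell_3)\le1.5\,\theta(\ell_1)$. Put $t=(\ell_2-\ell_3)/2$ and $\ell_*=\ell_3+t$. Define $\mathcal A_a$ by three conditions:

- the conclusion of Proposition 3.1 holds with $B'=B_a$;
- the points joined to distance $L/2$ in $\{f\ge\ell_3\}$ fill a fraction at most $1.7\,\theta(\ell_1)$ of $a^*$;
- $|f|,|\xi_z|\le\log L$ within distance $L$ of $B_a$.

These hold with probability tending to $1$, by Proposition 3.1, the ergodic theorem and (2.1). For $L$ large, Proposition 2.5 gives a connected $D$-blocking family $\mathcal B$ of good cells, and assertion 2 holds.

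For $a$ good, there is a continuum $\mathcal C_a\subset B_a\cap\{f\ge\ell_*\}$ filling a fraction at least $0.9\,\theta(\ell_1)$ of $a^*$ and of each of its neighbours. In particular its diameter is at least $L$. Also, the points joined to distance $L/2$ in $\{f\ge\ell_*\}$ fill a fraction at most $1.7\,\theta(\ell_1)$ of $a^*$. If $a$ and $b$ are good and adjacent, comparing volumes in $a^*$ shows that $\mathcal C_a$ meets $\mathcal C_b$. This proves assertion 1. ∎

## 4. Uniqueness at a fixed level

We now fix $\ell<\ell_c$.

### 4.1. A superpolynomial estimate

**Proposition 4.1.** *For every $N$ and every cube $Q$ of side $R\ge1$, the set $\{f\ge\ell\}$ has $U(Q,\sqrt R)$ with probability at least $1-C_NR^{-N}$.*

*Proof.* We may assume that $R$ is large. Choose $L\in[L_0,2L_0]$ with $R/L$ an integer, and put $D=R^{1/(4d+4)}$. Put $b=2\log L$ and $A=C_1\log L$, with $C_1$ such that $A>2b$ and $A\psi_*\ge b+1+|\ell|$. Increasing $L_0$, we may assume that
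$$
A\sum_{|z-y|>L}\psi_z(y)\le\min(1,\ell_*-\ell)\qquad\text{for all }y.\tag{4.1}
$$
From now on, constants may depend on $L_0$. Define
$$
\omega_z=\mathbf 1_{|\xi_z-A|\le b},\qquad \xi^0_z=\xi_z-A\omega_z,\qquad f^0=f'+\sum_z\xi^0_z\psi_z .
$$
Then $f=f^0+A\sum\omega_z\psi_z$. Conditionally on $(f',\xi^0)$, the $\omega_z$ are independent. If $|\xi_z^0|\le b$, the conditional probability that $\omega_z=1$ is
$$
\frac{\Phi'(\xi_z^0+A)}{\Phi'(\xi^0_z)+\Phi'(\xi_z^0+A)}\ge c>0.\tag{4.2}
$$

Let $S_a$ be the set of lattice points within distance $1$ of $B_a$. Given a component $\mathcal C$ of $\{f^0\ge\ell\}\cap Q$, call a cell $a$ a *port* if
$$
B_a\cap\mathcal C\ne\emptyset,\qquad f^0\ge-b-1\ \text{ on }B_a,\qquad |\xi^0_z|\le b\ \text{ on }S_a .
$$
Let $\mathcal G$ be the event that, for some $\mathcal C$, the ports form a $D$-blocking family. It depends only on $(f',\xi^0)$.

On the event of Proposition 3.2, $\omega$ vanishes within distance $L$ of $B_a$ for every $a\in\mathcal B$. By (4.1), the connected set $\bigcup\mathcal C_a$ lies in $\{f^0\ge\ell\}$, and the cells of $\mathcal B$ are ports. Hence $\mathbb P(\mathcal G^c)\le R^de^{-D/L}$.

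We condition on a value of $(f',\xi^0)$ in $\mathcal G$ and fix a corresponding $\mathcal C$. We write $P$ for the conditional law of $\omega$. Take a smooth function $0\le\chi\le1$, supported in $[-1,1]^d$ and equal to $1$ near $0$, and set
$$
u_\omega=f^0+A\sum_z\omega_z\,\psi_z\,\chi\big((\cdot-z)/D\big).
$$
On $Q$ this depends on finitely many $\omega_z$. It has the following properties.

- It is increasing in $\omega$, and $\|u_\omega-f\|_{C^1}=O(R^{-\infty})$ uniformly in $\omega$.
- Changing $\omega$ on $S_a$ changes $u_\omega$ only within distance $2D$ of $a$.
- If $a$ is a port and $\omega=1$ on $S_a$, then $u_\omega\ge\ell$ on $B_a$.

**Lemma 4.2.** *Let $x\in Q$. The $P$-probability that the component of $x$ in $\{u_\omega\ge\ell\}\cap Q$ reaches distance $\sqrt R/4$ from $x$ and does not meet $\mathcal C$ is at most $e^{-R^{1/5}}$.*

*Proof.* We proceed layer by layer, as in [CCN], and use a multivalued map, as in [DST]. Put $w=2dD\log_2R$. For $j\ge1$, let $K_j(\omega)$ be the component of $x$ in
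$$
\{y\in Q:\ u_\omega(y)\ge\ell,\ |y-x|\le jw\}.
$$
Let $E_j$ be the event that $K_j$ reaches distance $jw$ from $x$ and does not meet $\mathcal C$. These events decrease with $j$. We claim that
$$
P(E_{j+1})\le CD^d\,P(E_j\setminus E_{j+1}).\tag{4.3}
$$
This gives $P(E_n)\le e^{-c(n-1)/D^d}$, and the lemma follows with $n=\lfloor\sqrt R/(4w)\rfloor$.

To prove (4.3), let $\Sigma=\{|y-x|=(j+\frac12)w\}$, and give each cell the weight $\mu(a)=2^{-\operatorname{dist}(a,\Sigma)/D}$. Call a port *admissible* if it lies in
$$
\{jw+2D<|y-x|<(j+1)w-2D\}.
$$
For $\omega\in E_{j+1}$, let $I(\omega)$ be the set of admissible ports met by $K_{j+1}(\omega)$. This continuum meets $\Sigma$, so it meets a port within distance $D$ of $\Sigma$. Therefore
$$
\mu(I(\omega))\ge1/2.\tag{4.4}
$$

For $a\in I(\omega)$, let $\omega^a$ be obtained by setting $\omega=1$ on $S_a$. This does not change $K_j$, and it joins $K_{j+1}$ to $\mathcal C$ through $B_a$. Thus $\omega^a\in E_j\setminus E_{j+1}$. For a configuration $\zeta$, put
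$$
J(\zeta)=\{a:\ \zeta=\omega^a\text{ for some }\omega\in E_{j+1}\text{ with }a\in I(\omega)\}.
$$
The essential point is the inequality
$$
\mu(J(\omega^a))\le CD^d\mu(I(\omega))\qquad(\omega\in E_{j+1},\ a\in I(\omega)).\tag{4.5}
$$

Put $\zeta=\omega^a$ and $K=K_{j+1}(\omega)$. Let $a'\in J(\zeta)$, and write $\zeta=\tilde\omega^{a'}$ with $\tilde\omega\in E_{j+1}$. We first show that $K$ comes within distance $2D$ of $a'$.

Suppose that it does not. Since $K$ meets $a$, the sets $S_a$ and $S_{a'}$ are disjoint. So $\tilde\omega=1$ on $S_a$, and $u_{\tilde\omega}\ge\ell$ on $B_a$. On $K$ we have $u_{\tilde\omega}=u_\zeta\ge u_\omega\ge\ell$. Hence $K\cup B_a$ joins $x$ to $\mathcal C$ in the configuration $\tilde\omega$. This contradicts $\tilde\omega\in E_{j+1}$.

It follows that $K$ contains a continuum of diameter at least $D$ within distance $3D$ of $a'$. This continuum meets a port $a''$, and $\mu(a')\le16\mu(a'')$. There are two cases.

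- If $a''$ is admissible, it belongs to $I(\omega)$, and it arises from at most $CD^d$ cells $a'$.
- If it is not, then $\operatorname{dist}(a'',\Sigma)\ge w/2-3D$, so $\mu(a')\le CR^{-d}$.

There are at most $R^d$ cells. Summing over $a'$ gives $\mu(J(\zeta))\le CD^d\mu(I(\omega))+C$. By (4.4), this proves (4.5).

The cardinality of $S_a$ is bounded. By (4.2), $P(\{\omega:\omega^a=\zeta\})\le CP(\zeta)$ for every port $a$. Consequently
$$
P(E_{j+1})=\sum_{\omega\in E_{j+1}}P(\omega)\sum_{a\in I(\omega)}\frac{\mu(a)}{\mu(I(\omega))}
\le CD^d\sum_{\zeta\in E_j\setminus E_{j+1}}P(\zeta)\sum_{a\in J(\zeta)}\frac{\mu(a)}{\mu(J(\zeta))}.
$$
The last inner sum is at most $1$. This proves (4.3) and the lemma. ∎

We return to Proposition 4.1. Put $\tau=R^{-N-d-1}$. By (2.1) and Lemma 2.3, outside an event of probability $O(R^{-N})$, the function $f$ is $\tau$-stable on $Q$ and $\|f\|_{C^2(Q)}\le\log R$.

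Consider a point where $u_\omega$ attains its maximum on a component of $\{u_\omega\ge\ell\}\cap Q$. The derivatives tangent to the smallest face containing that point vanish. By stability, $u_\omega\ge\ell+\tau/2$ there. So every component contains a point of a fixed $\tau^2$-net of $Q$, whose cardinality is polynomial in $R$.

Apply Lemma 4.2 to all points of this net. Outside a further event of probability $O(R^{-\infty})$, every component of diameter at least $\sqrt R-2$ contains $\mathcal C$. Since the ports are $D$-blocking, $\mathcal C$ meets every subcube of side $D+16L$. Thus $\{u_\omega\ge\ell\}$ has $U(Q,\sqrt R-2)$, and Lemma 2.2 concludes the proof. ∎

### 4.2. Exponential decay

To use Proposition 2.5 for every $\beta>d$, we need uniqueness to survive perturbations of size $R^{-d/2}$. Such perturbations do change the topology, but only at sparse places.

**Proposition 4.3.** *Let $Q$ have side $R$. With probability tending to $1$ as $R\to\infty$, the set $\{g\ge\ell\}$ has $U(Q,R/30)$ for every $g\in C^2(Q)$ such that $\|g-f\|_{C^1(Q)}\le R^{-d/2}$.*

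*Proof.* Tile $Q$ by cells of side $\rho\sim R^{1/8}$, and let $W_a$ be their windows, as in Lemma A.2. By Proposition 4.1, with probability tending to $1$, the set $\{f\ge\ell\}$ has $U(W_a,\rho/20)$ for every $a$.

Call $a$ *unstable* if $f$ is not $2R^{-d/2}$-stable on $W_a$. By (2.1) and Lemma 2.3, the probability of finding three unstable cells with mutual distances in $[10\rho,100\rho]$ is at most
$$
C(R/\rho)^d\big(\rho^d(\log R)^{d+1}R^{-d/2}\big)^3+O(R^{-\infty})=R^{-d/4+o(1)}.
$$
If there are no such cells, the components of the union of the unstable cells have diameter less than $50\rho$. Lemma A.1 then gives a connected $50\rho$-blocking family of stable cells. For each of them, $\{g\ge\ell\}$ has $U(W_a,\rho/10)$ by Lemma 2.2. Lemma A.2 gives $U(Q,150\rho)$. ∎

**Proof of Theorem 1.** Tile $Q$ by cells of side $L\in[L_1,2L_1]$, where $L_1$ is a large constant. We may assume that $r\ge6L_1$. Put $t=(3L)^{-d/2}$. Let $\mathcal A_a$ be the set of $g_0\in C^2(W_a)$ such that $\{g\ge\ell\}$ has $U(W_a,L/10)$ for every $g\in C^2(W_a)$ with $\|g-g_0\|_{C^1}\le t$.

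By Proposition 4.3, $\mathbb P(f\in\mathcal A_a)\to1$ as $L\to\infty$. Also $L^{-\beta}/t^2\to0$, since $\beta>d$. So Proposition 2.5 applies to $Y=(f,\nabla f)$ when $L_1$ is large. Outside an event of probability at most $R^de^{-r/(3L)}$, there is a connected $(r/3)$-blocking family of cells for which $\{f\ge\ell\}$ has $U(W_a,L/10)$. Lemma A.2 gives (1.1).

If $|\ell|<\ell_c$, we apply this also to $-f$ at the level $-\ell$. We may assume that $r\le R/3$, since $U(Q,r)$ becomes weaker as $r$ grows. Lemma A.3 then gives the result for $\{f=\ell\}$. ∎

## 5. Application to random hypersurfaces

Let $M$ be a compact connected Riemannian manifold without boundary, of dimension $d\ge3$. Let $u_h$ be smooth centered Gaussian fields on $M$, with $h\to0$. Given $x\in M$ and an orthonormal frame at $x$, put $f_{h,x}(y)=u_h(\exp_x(hy))$. We assume, uniformly in $x$ and in the frame:

- **(H1)** The covariance of $f_{h,x}$ converges to $e^{-\|y-y'\|_2^2/2}$, locally uniformly with all derivatives.
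- **(H2)** The field $(f_{h,x},\nabla f_{h,x})$ satisfies (2.2) with $\beta=d+1$ on $\{|y|\le c_0/h\}$.

There are two basic examples. The first is the Kostlan polynomial of degree $n$ on $\mathbb S^d$, with covariance $(x\cdot x')^n$ and $h=n^{-1/2}$. The second uses an orthonormal eigenbasis, $-\Delta e_j=\lambda_j^2e_j$, and independent standard Gaussians $g_j$:
$$
u_h=(2\pi h^2)^{d/4}\sum_je^{-h^2\lambda_j^2/4}g_je_j .
$$
For it, (H1) and (H2) follow from the small-time expansion of the heat kernel.

In this section $f$, $\theta$ and $\ell_c>0$ refer to the Bargmann–Fock field.

**Theorem 2.** *Let $|\ell|<\ell_c$, for instance $\ell=0$.*

1. *For every $N$ there is $C$ such that the following holds with probability at least $1-h^N$, for $h$ small. Each of $\{u_h\ge\ell\}$, $\{u_h\le\ell\}$ and $\{u_h=\ell\}$ has exactly one component of diameter greater than $Ch|\log h|$. This giant component passes within distance $Ch|\log h|$ of every point of $M$.*
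2. *The volume of the giant component of $\{u_h\ge\ell\}$ converges in probability to $\theta(\ell)\operatorname{Vol}(M)$.*
3. *There is $c>0$ such that, with probability tending to $1$, the giant component $\Gamma_h$ of $\{u_h=\ell\}$ satisfies $b_i(\Gamma_h;\mathbb Z/2)\ge ch^{-d}$ for $1\le i\le d-2$.*

*Proof.* **Uniqueness.** For $|y_0|=O(|\log h|)$, the rescaled change of normal coordinates from $x$ to $\exp_x(hy_0)$ is asymptotically a rigid motion. By (H1), $f_{h,x}(y_0+\cdot)$ therefore converges in law to $f$ in $C^2_{\rm loc}$, uniformly in $x$ and $y_0$.

Repeat the proof of Theorem 1 with a fixed large $L$. Replace $\mathcal A_a$ by its open $t/2$-neighbourhood, and $t$ by $t/2$. By convergence in law and (H2), Proposition 2.5 applies for $h$ small. So (1.1) holds for the three sets associated with $f_{h,x}$, in centered cubes whose side is a multiple of $L$ and is $O(|\log h|)$. The constants do not depend on $h$ or $x$.

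Take $r=C_N|\log h|$ and $R\sim100\,dr$, and apply this at all points of an $h$-net of $M$. With probability at least $1-h^N$, property $U(Q,r)$ holds in all these charts. The main component in one chart contains a continuum of Riemannian diameter at least $2\sqrt d\,rh$ within distance $5\sqrt d\,rh$ of the centre. This continuum belongs to the main component of each neighbouring chart. Since $M$ is connected, all the main components are joined. Any component of diameter greater than $Crh$ contains one of them. This proves assertion 1.

The proof of Corollary 1.1 now gives, for $m$ fixed and $k$ large,
$$
\limsup_{h\to0}\ \sup_x\ \mathbb P\big(\text{a non-giant component of diameter}\ge kh\text{ meets }B(x,mh)\big)\le Ce^{-ck}.\tag{5.1}
$$

**Volume.** Let $\Psi$ be a bounded functional on the $C^2$ functions on a fixed cube, continuous at almost every sample of $f$. By (H1) and (H2), the fields $f_{h,x}$ and $f_{h,x'}$ are asymptotically independent when $h\ll\operatorname{dist}(x,x')\le c_0/2$. Cut $M$ into finitely many small pieces and compute variances. This shows that the average of $\Psi(f_{h,x})$ over $x$ converges in probability to $\mathbb E\Psi(f)$. The average may be taken over $M$, or over any $h$-separated set of at least $ch^{-d}$ points.

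Take for $\Psi$ the indicator that $0$ is joined to $\partial[-k,k]^d$ in the excursion set. It is almost surely continuous by Lemmas 2.2 and 2.3, and $\mathbb E\Psi(f)\to\theta(\ell)$ as $k\to\infty$. Together with (5.1), this proves assertion 2.

**Topology.** Let $T$ be $\mathbb S^i\times\mathbb S^{d-1-i}$ with an open ball removed. We first show that, with positive probability, an unbounded component of $\{f=\ell\}$ contains a copy of $T$.

Almost surely there is an unbounded component. Indeed, by Theorem 1 and the Borel–Cantelli lemma, the main components in the cubes $[-2^j,2^j]^d$ are eventually nested. By Lemma 2.3 and (2.1), there is also almost surely $\tau>0$ such that
$$
\max(|f(y)-\ell|,|\nabla f(y)|)\ge\tau(1+|y|)^{-d-1}\qquad\text{on }\mathbb R^d .
$$
In a small ball, take the connected sum of an unbounded component with $\mathbb S^i\times\mathbb S^{d-1-i}$. The new hypersurface is a regular level set of $f+v$, with $v\in C^2_c$. The proof of Lemma 2.2 applies on $\mathbb R^d$. It shows that $f+v'$ has the required property whenever $(1+|y|)^{d+1}(v-v')$ is small enough in $C^1$.

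A fixed countable family of functions $v'$ with $\widehat{v'}\in C_c^\infty$ approximates every $v$ in this sense. So, for one of them, $f+v'$ has the property with positive probability. This $v'$ belongs to the Cameron–Martin space of $f$. Hence $f$ itself has the property with positive probability.

Choose $m$ such that, with probability $p_0>0$, the copy of $T$ can be found in $(-m,m)^d$. For $k>m$, let $H_k$ be the event that a copy of $T$ in $(-m,m)^d$ lies in the level set and is joined within it to $\partial[-k,k]^d$. By Lemma 2.2, almost every sample of $f$ in $H_k$ is an interior point of $H_k$. So there is a continuous functional $0\le\Psi\le\mathbf 1_{H_k}$ with $\mathbb E\Psi(f)\ge p_0/2$.

Average $\Psi(f_{h,x})$ over $ch^{-d}$ points whose chart cubes $[-m,m]^d$ are disjoint, and use (5.1) with $k$ arbitrarily large. With probability tending to $1$, $\Gamma_h$ contains at least $cp_0h^{-d}/4$ disjoint copies of $T$. Each contains an $i$-sphere and a $(d-1-i)$-sphere meeting transversally at one point. Since $\Gamma_h$ is almost surely a smooth closed hypersurface, the intersection pairing shows that these $i$-spheres are independent in $H_i(\Gamma_h;\mathbb Z/2)$. This proves assertion 3. ∎

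## Appendix A. Some topological lemmas

These facts are standard in coarse-graining arguments; compare [Pi].

**Lemma A.1.** *Let $\Omega$ be a cube of side at least $2r$, or a cubical shell of thickness at least $2r$, tiled by cells. Let $F$ be a union of cells whose components have diameter less than $r$. Then the remaining cells contain a connected $r$-blocking family.*

*Proof.* Each component $F_i$ lies in a cube $Q_i$ of side less than $r$, and $\Omega\setminus Q_i$ is connected. Let $O_i$ be the component of $\Omega\setminus F_i$ containing $\Omega\setminus Q_i$. The sets $\Omega\setminus O_i$ are compact and connected, have diameter less than $r$, and are pairwise nested or disjoint. Hence $O=\bigcap O_i$ meets every connected set of diameter at least $r$.

Since $d\ge3$, $\Omega$ is simply connected. By the Phragmén–Brouwer property [Wi, Chapter II], a closed set separating two points of $\Omega$ has a component that separates them. So $O$ lies in one component of $\Omega\setminus F$. We take the cells that meet this component. ∎

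Let $Q$ be tiled by at least $3^d$ cells of side $L$. The *window* $W_a$ of a cell $a$ is a cube of side $3L$, made of cells of $Q$, which contains all the cells adjacent to $a$.

**Lemma A.2.** *Let $r\ge L$. If a closed set $Z$ has $U(W_a,L/10)$ for every $a$ in a connected $r$-blocking family, then it has $U(Q,3r)$.*

*Proof.* The main component in $W_a$ meets the central cube of side $L/10$ of $a$, and it leaves $a$. So it contains a continuum in $a$ of diameter at least $L/10$. This continuum belongs to the main component in $W_b$ for every adjacent cell $b$ of the family. All these main components therefore lie in one component $\mathcal C$ of $Z\cap Q$.

A subcube of side $3r$ contains a cell of the family, so it meets $\mathcal C$. A component of diameter at least $3r$ meets a cell $a$ of the family. It then contains a continuum in $W_a$ of diameter at least $L$, so it equals $\mathcal C$. ∎

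**Lemma A.3.** *Let $g\in C^2(Q)$ be $\tau$-stable for some $\tau>0$, where $Q$ has side at least $3r$. If $\{g\ge\ell\}$ and $\{g\le\ell\}$ have $U(Q,r)$, then so does $\{g=\ell\}$.*

*Proof.* Form the graph whose vertices are the components of the two excursion sets and whose edges are the components of the level set. By stability, these edges are finitely many two-sided hypersurfaces transverse to the faces. Since $Q$ is simply connected, the graph is a tree.

Let $\Gamma$ be an edge on the path between the two main components. Every subcube of side $r$ meets both main components, so it meets $\Gamma$. In particular $\Gamma$ has diameter at least $r$. Any edge of diameter at least $r$ has the two main components as its endpoints, and a tree has at most one such edge. ∎
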